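\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\w{\wedge}
\def\ol{\overline}
\def\pa{\partial}
\def\e{\varepsilon}
\def\V{\mathcal V}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\I{\mathcal I}
\def\Lap{\mathcal L}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gscal}{Gscal}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Existence and uniqueness of generalized K\"ahler structures with constant scalar curvature\\ on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a del Pezzo surface and $\beta$ a holomorphic Poisson structure on $X$ with smooth zero divisor. We prove that every K\"ahler class of $X$ contains exactly one generalized K\"ahler structure of symplectic type with Poisson tensor $\beta$ and constant scalar curvature. The tensor $\beta$ need not be small, and the class need not contain a K\"ahler metric of constant scalar curvature. In particular, the theorem applies to the blow-ups of $\mathbb CP^2$ at one and two points, where the Matsushima--Lichnerowicz theorem excludes such K\"ahler metrics in every class. The proof is a continuity method. Its a priori estimates rest on the fact that the symplectic volume form is bounded above by the volume form of the meromorphic $2$-form $\beta^{-1}$.
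\end{abstract}

\section{Introduction}

By the theorem of Matsushima and Lichnerowicz, a del Pezzo surface with a K\"ahler metric of constant scalar curvature has a reductive Lie algebra of automorphisms. Tian \cite{Ti} proved that this is the only obstruction in the anticanonical class, and Bando and Mabuchi \cite{BM} proved uniqueness up to automorphisms. In other classes there are further obstructions.

Generalized K\"ahler geometry \cite{Gu} adds a holomorphic Poisson structure to the data. For structures of symplectic type, a scalar curvature was defined as a moment map by Goto \cite{G1}, and in the toric case by Boulanger \cite{Bo}. In \cite{G2} Goto asked when this curvature can be made constant. He proved a reductivity obstruction, computed it for the nine types of plane cubics, and obtained solutions by deforming K\"ahler metrics of constant scalar curvature without holomorphic vector fields. Apostolov, Streets and Ustinovskiy \cite{ASU} formulated existence and uniqueness as a generalized K\"ahler Calabi program. They proved uniqueness in the toric case, and in general for two solutions that are joined by a smooth geodesic. Recently Apostolov, Pym and Streets \cite{APS} conjectured a Yau--Tian--Donaldson correspondence for small Poisson tensors. They proved existence in the anticanonical class of a K\"ahler--Einstein Fano manifold for all sufficiently small multiples of a polystable Poisson tensor.

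Outside the toric case, these existence results are perturbations of a K\"ahler solution, and uniqueness is conditional. We solve both problems for the general Poisson structure on every del Pezzo surface.

\begin{theorem}\label{main}
Let $X$ be a del Pezzo surface and $\beta\in H^0(X,K_X^{-1})$ a Poisson structure whose zero divisor is smooth. Then every K\"ahler class of $X$ contains a unique symplectic form $F$ which defines a generalized K\"ahler structure of symplectic type with Poisson tensor $\beta$ and constant scalar curvature.
\end{theorem}

Uniqueness holds among all structures with the given class and Poisson tensor. Since $\beta$ may be replaced by any nonzero multiple, the existence assertion in the conjecture of \cite{APS} holds for these surfaces without a stability hypothesis and without a bound on the size of $\beta$. We do not treat singular anticanonical curves. For them the statement is false in general, by the obstruction of \cite{G2}.

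In Section \ref{sec:gk} we describe the structures by their volume forms. In Section \ref{sec:scal} we compute the scalar curvature and set up a continuity path, modelled on that of Chen \cite{Ch}. A generalized K\"ahler structure has no global plurisubharmonic potential, and its two complex structures may approach $I=-J$, where ellipticity degenerates. Sections \ref{sec:pot}--\ref{sec:upper} deal with these two difficulties. Section \ref{sec:pot} compares a generalized K\"ahler structure with the K\"ahler metric that has the same volume form. Section \ref{sec:energy} estimates the Mabuchi functional. Both allow errors that are powers of $\log S$, where $S$ is the supremum to be estimated, and Section \ref{sec:upper} gains a power of $S$ and so bounds it. Section \ref{sec:higher} adapts the higher order estimates of Chen and Cheng \cite{CC}. In Section \ref{sec:proof} we prove Theorem \ref{main}, obtaining uniqueness by following the path backwards as in \cite{BM}, and give examples. Our use of auxiliary Monge--Amp\`ere equations as barriers follows \cite{CC,GPSS}.

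\section{Generalized K\"ahler structures of symplectic type on del Pezzo surfaces}\label{sec:gk}

\subsection{Notation and preliminary results}

Let $X=(M,J)$ and $\beta$ be as in Theorem \ref{main}, and let $D$ be the elliptic curve $\{\beta=0\}$. We write $dd^c=i\pa\ol\pa$. Fix a K\"ahler form $\omega_0$ in the given class and a volume form $dV$ whose Ricci form $\chi$ is positive. Put
\[
V=\int_X\omega_0^2,\qquad c=\frac1V\int_X\chi\w\omega_0,\qquad \Omega=\beta^{-1},\qquad m=2\,\Omega\w\ol\Omega,\qquad \ell=\log\frac m{dV}.
\]
We scale $dV$ so that $\ell\ge1$. Then $dd^c\ell=\chi-2\pi[D]$ and $\int_Xm=\infty$. Fix $\kappa_0>0$ with $2\kappa_0\chi\le\omega_0$.

A real $2$-form $\Sigma$ is called \emph{taming} if it is closed and $\Sigma^{1,1}>0$. For a real $1$-form $\eta$ put
\[
|\eta|^2_\Sigma=i\eta^{1,0}\w\eta^{0,1}\w\Sigma,\qquad \|\eta\|_\Sigma^2=\int_X|\eta|_\Sigma^2 .
\]
Integration by parts gives
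\begin{equation}\label{pshenergy}
\|d\psi\|_\Sigma^2\le A\,\osc\psi\int_X\chi\w\Sigma\qquad\text{if } dd^c\psi\ge-A\chi.
\end{equation}
If $\Sigma^2\le K(\Sigma^{1,1})^2$, then
\begin{align}
|\eta\w\eta'\w\Sigma|&\le C\sqrt K\,|\eta|_\Sigma|\eta'|_\Sigma,\label{cs}\\
\int_Xw^2e^{r/A}dd^cr\w\Sigma&\le CKA\,\|dw\|_\Sigma^2\qquad\text{if }0\le r\le A.\label{hardy}
\end{align}
The first inequality is linear algebra. For the second, integrate by parts and absorb the cross term using \eqref{cs}. We also use $(\rho\w\rho')^2\ge\rho^2\rho'^2$ for semipositive $(1,1)$-forms.

Besides Yau's theorem we need the following results.
\begin{itemize}
\item[(B)] (Buchdahl \cite{Bu}.) Let $\rho$ be a real $dd^c$-closed $(1,1)$-form on $X$. If $\int\rho^2>0$, $\int\rho\w\chi>0$, and $\rho$ has positive integral on every curve, then $\rho+dd^cy>0$ for some smooth $y$.
\item[(C)] (Cherrier \cite{Che}, Tosatti--Weinkove \cite{TW}.) Let $\rho$ be a Hermitian form and $\nu$ a volume form. The equation $(\rho+dd^cy)^2=e^y\nu$ has a smooth solution with $\rho+dd^cy>0$. So does $(\rho+dd^cy)^2=k\nu$ for some constant $k>0$.
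\item[(K)] (\cite{Ho,Ti0}, Ko\l odziej \cite{Ko}.) Let $\omega'$ range over a compact set of K\"ahler forms, and let $\psi$ be $\omega'$-plurisubharmonic with $\sup\psi=0$. Then $\int e^{-\psi/C}dV\le C$. If $(\omega'+dd^c\psi)^2/dV$ is bounded in $L^2$, then $\psi$ is uniformly bounded.
\end{itemize}

\subsection{Description by volume forms}

We use the bihermitian description, as in \cite{ASU}. After a closed $b$-field transformation, a generalized K\"ahler structure of symplectic type on $X$ is a taming form $F$ such that the almost complex structure $I$ defined by $F(I\cdot,\cdot)=-F(\cdot,J\cdot)$ is integrable. Its metric $g$ has fundamental form $\omega=F^{1,1}$. Up to a universal nonzero factor, which does not affect Theorem \ref{main}, its Poisson tensor is the $(2,0)$-part of $F^{-1}$. We normalize it as $(\eta,\eta')\mapsto-2\eta\w\eta'\w F/F^2$ on $(1,0)$-forms.

Put $v=F^2$ and $a=v/m$. The Poisson tensor is $\beta$ exactly when
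\begin{equation}\label{structure}
F=\omega-a(\Omega+\ol\Omega).
\end{equation}
The form $a\ol\Omega$ is smooth and depends linearly on $v$. From \eqref{structure},
\[
\omega^2=(1-a)v,\qquad F\w\Omega=-v/2,\qquad 0\le a<1 .
\]
For a taming form satisfying \eqref{structure}, $I$ is automatically integrable (cf.\ \cite{AGG,Hi}). Indeed, $\Omega_I=\Omega+F$ is closed, $\Omega_I^2=0$ and $\Omega_I\w\ol\Omega_I=\Omega\w\ol\Omega$. Its kernel is $F$-orthogonal to that of $\Omega$, so it is $T_I^{0,1}$. The identity $F=-2g(I+J)^{-1}$ gives $|(I-J)\eta|_g=2\sqrt a\,|\eta|_g$; in particular $I=J$ along $D$. The definition of $I$ gives $dw\w d_I^c\xi\w F=d\xi\w d^cw\w F$, and hence
\begin{equation}\label{adjoint}
\int_Xw\,dd_I^c\xi\w F=\int_X\xi\,dd^cw\w F .
\end{equation}

Let $\V$ be the convex set of smooth volume forms $v$ with $v<m$ and $\int v=V$. The next lemma is a direct application of (B) and (C).

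\begin{lemma}\label{param}
For each $v\in\V$ there is a unique taming form $F\in[\omega_0]$ satisfying $F^2=v$ and \eqref{structure}. It depends smoothly on $v$. Its variation is $\dot F=dd_I^c\xi$, where $\xi$ is determined up to a constant by $2\,dd_I^c\xi\w F=\dot v$.
\end{lemma}
\begin{proof}
Since $H^{0,2}(X)=0$, there is a real $1$-form $\alpha$ with $(d\alpha)^{0,2}=-a\ol\Omega$. The form $\rho=\omega_0+(d\alpha)^{1,1}$ is $dd^c$-closed, has the same degrees on curves and against $\chi$ as $\omega_0$, and satisfies $\int\rho^2=\int(1-a)v>0$. By (B) and (C) we can solve $(\rho+dd^cu)^2=k(1-a)v$, and integration gives $k=1$. Take $F=\omega_0+d\alpha+dd^cu$.

An exact real $(1,1)$-form which is primitive for some Hermitian metric vanishes, since its square is nonpositive and has integral zero. Applied to the difference of two solutions, this proves uniqueness. Smooth dependence, also in H\"older spaces, follows from the implicit function theorem. The equation for $\xi$ is solvable by \eqref{adjoint} and the maximum principle. The exact form $\dot F-dd_I^c\xi$ has zero product with $F$ and with $\Omega_I$, hence with $\Omega$. It is therefore a primitive $(1,1)$-form, and vanishes.
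\end{proof}

\section{Scalar curvature and the continuity path}\label{sec:scal}

For $v\in\V$ put
\begin{equation}\label{deff}
f=\log\frac{v}{(1-a)\,dV}+\frac a{1-a}.
\end{equation}
Off $D$ we have $f-\ell=\theta+e^\theta$, where $\theta=\log\frac a{1-a}$. At each point $v$ is an increasing function of $f\in\mathbb R$, and $\dot f=\dot v/((1-a)^2v)$. For $S\ge1$,
\begin{equation}\label{fS}
f\le S\quad\Longrightarrow\quad \frac v{1-a}\le e^SdV,\qquad 1-a\ge\frac1{2S}.
\end{equation}

\begin{proposition}\label{scal}
The scalar curvature satisfies $\Gscal\cdot F^2=4(\chi-dd^cf)\w F$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.1]{ASU}, Goto's moment map is
\[
\Gscal=\mathrm{Scal}_g-\tfrac1{12}|H|^2+2\Delta\Psi-|d\Psi|^2,\qquad\Psi=\log(\omega^2/F^2)=\log(1-a),
\]
where $H$ is the torsion $3$-form and $\Delta=-d^*d$. Let $\vartheta$ be the Lee form. Since $dd^c\omega=0$, we have $\mathrm{Scal}_g=s^{\rm Ch}-\frac12|\vartheta|^2$, where $s^{\rm Ch}$ is the Chern scalar curvature \cite{Ga}. Also $\frac1{12}|H|^2=\frac12|\vartheta|^2$.

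We compute off $D$. From $\vartheta\w\omega=da\w(\Omega+\ol\Omega)$ we get $\langle\vartheta,da\rangle=0$ and $|\vartheta|^2=|da|^2/(a(1-a))$. Thus $\Delta w=4\,dd^cw\w\omega/\omega^2$ for functions $w$ of $a$. As $\omega^2=a(1-a)m$, we have $s^{\rm Ch}=-\Delta\log(a(1-a))$. Adding the terms gives
\[
\Gscal=-\Delta\theta-a|d\theta|^2=-(1-a)\Delta(\theta+e^\theta)=-4\,dd^c(f-\ell)\w F/F^2.\qedhere
\]
\end{proof}

Define $\varphi=\varphi(v)$, up to a constant, by the linear equation
\begin{equation}\label{defphi}
(\chi+dd^c\varphi)\w F=cF^2 .
\end{equation}
For $\tau\in[0,1]$ we consider the equation
\begin{equation}\label{path}
f+\tau\varphi=\text{constant}.
\end{equation}
For $\tau=1$ it says that $\Gscal$ is constant. For $\tau=0$ it has exactly one solution $v_0\in\V$, because the mass of $v$ increases from $0$ to $\infty$ with the constant value of $f$.

\begin{lemma}\label{closed}
There is a function $\E$ on $\V$ with $\E(v_0)=0$ and $d\E(\dot v)=-\int\varphi\,\dot v$.
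\end{lemma}
\begin{proof}
Put $\hat\chi=2cF-\chi-dd^c\varphi$. Then $\hat\chi\w\Omega_I=cv-cv=0$, so the closed form $\hat\chi$ has type $(1,1)$ for $I$. Let $\delta_1,\delta_2$ be two variations, with functions $\xi_1,\xi_2$ as in Lemma \ref{param}. Differentiating \eqref{defphi} gives $dd^c\delta_2\varphi\w F=\hat\chi\w dd_I^c\xi_2$. By \eqref{adjoint},
\[
\int\delta_2\varphi\;\delta_1v=2\int\xi_1\,\hat\chi\w dd_I^c\xi_2 .
\]
This is symmetric in $\xi_1,\xi_2$. So the $1$-form is closed, and $\V$ is convex.
\end{proof}

The solutions of \eqref{path} are the critical points of the twisted Mabuchi functional
\[
\M_\tau(v)=\int_X v\log\frac v{(1-a)\,dV}-\tau\,\E(v).
\]

\begin{lemma}\label{hessian}
At a solution of \eqref{path} the Hessian $\int(\dot f+\tau\dot\varphi)\dot v$ of $\M_\tau$ is positive definite.
\end{lemma}
\begin{proof}
We have $dd^c(f+\tau\varphi)\w F=-Gv$, where $G=\frac14\Gscal-(1-\tau)\chi\w F/F^2-\tau c$. At a solution $G=0$, and by \eqref{adjoint} the Hessian is $-2\int\xi\dot Gv$.

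Let $i_ZF=d\xi$. Then $\dot F=\frac12L_{JZ}F$. Since $G=0$, we may compute $\dot G$ instead from the variation $\dot F=0$, $\dot J=-\frac12JL_ZJ$, $\dot\chi=-\frac12d\,i_{JZ}\chi$. The almost complex structures tamed by $F$ form a K\"ahler manifold with complex structure $\dot J\mapsto J\dot J$, and $\Gscal$ is the moment map for the Hamiltonian group \cite{G1,G2,ASU}. Hence the Hessian is
\[
c_0\|L_ZJ\|^2+\frac{1-\tau}2\int\chi(Z,JZ)\,v
\]
with a constant $c_0\ne0$. The part of highest order in $\xi$ is $\int\dot f\dot v>0$, so $c_0>0$. This proves the lemma for $\tau<1$.

If $L_ZJ=0$, then $Z$ preserves $\beta$ and is tangent to $D$. Its restriction to the elliptic curve $D$ is holomorphic and Hamiltonian, so it vanishes. Then $i_Z\Omega$ is a holomorphic $1$-form on $X$, and $Z=0$.
\end{proof}

\section{Potentials near the anticanonical curve}\label{sec:pot}

In Sections \ref{sec:pot}--\ref{sec:upper}, $S$ is large and $v\in\V$ satisfies $f\le S$. Put
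\[
L=\log S,\qquad R=1+\int_X\ell\,v,\qquad\mu=\tfrac12(v+v_0).
\]
Constants $C$ are independent of $v$, $S$ and $\tau$. We write $A\lesssim B$ for $A\le CL^CB$, and $\tilde O(B)$ for a quantity whose absolute value is $\lesssim B$. A volume form $\nu$ is called \emph{admissible} if $\nu\le C\mu$. Then $\nu\le C\min(1,e^{S-\ell})\,m$ and $\int\ell\,\nu\le CR$.

\subsection{Charts along the curve}

For $k\ge1$ put
\[
\sigma_k=\log(e^{-k}+e^{-\ell}),\qquad \chi_k=\chi+dd^c\sigma_k .
\]
Then $-k\le\sigma_k\le0$. The form $\chi_k$ is K\"ahler, equals $dd^c\log(1+e^{\ell-k})$ off $D$, and is the Ricci form of $dV_k=e^{-\sigma_k}dV$.

Cover $D$ by finitely many coordinate systems in which $D=\{z_1=0\}$ and $\ell=-\log|z_1|^2+h(z)$. The \emph{charts of level $k$} are $(\zeta,z_2)$, where $\zeta=e^{k/2}z_1$ ranges over a fixed large disc. For bounded $k$ we use a fixed atlas of $X$. As $k\to\infty$, the transition maps and the functions $h(e^{-k/2}\zeta,z_2)$ converge smoothly, and $h(0,z_2)$ is strictly subharmonic. Consequently the following objects are bounded in $C^\infty$ and equivalent to their Euclidean counterparts, uniformly in $j$ and $k$:
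\begin{itemize}
\item $\chi_k$ and $dV_k$, in the charts of level $k$;
\item $e^{k-j}\chi_k$, $dV_k$ and $m$ on the shell $\{|\ell-j|<3\}$, in the charts of level $j\le k$.
\end{itemize}
In particular,
\begin{equation}\label{chik}
\int_{\ell\ge k}\chi_k\w\chi\ge C^{-1},\qquad\int_X(k-\ell)_+\,\chi_k\w\chi\le C .
\end{equation}

\subsection{K\"ahler potentials}

In this subsection $\omega'$ is $\chi$ or $\omega_0+\kappa\chi$ with $|\kappa|\le\kappa_0$.

\begin{lemma}\label{barrier}
Let $w$ be smooth and let $\nu\le Ce^SdV$ be a volume form. Assume that $(\omega'+dd^cw)^2\le\nu$ wherever $\omega'+dd^cw\ge0$. If $\nu(w<t)\le\e^2$, where $\e$ is small and $\e\ge1/S$, then $w\ge t-C\e S$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a cutoff function supported in $\{w<t\}$ and equal to $1$ on $\{w\le t-1\}$. For $\e'=C\e\le1$ solve
\[
(\omega'+dd^c\psi)^2=\e'^{-2}\lambda\nu+k\,dV,\qquad\sup\psi=0,
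\]
where the constant $k>0$ is fixed by the total mass. At a minimum of $w-\e'\psi$ we have $\omega'+dd^cw\ge\e'(\omega'+dd^c\psi)$, which forces $\lambda<1$. Hence $w\ge t-1+\e'\psi$ on $X$.

By (K), the set $\{w<t-C\e S\}$ has $dV$-measure at most $e^{-4S}$. Repeat the argument at this level with $\e'=1$. The new right-hand side is bounded in $L^2$, so the new $\psi$ is bounded by (K).
\end{proof}

\begin{proposition}\label{kahler}
Suppose that $(\omega'+dd^c\psi)^2=\nu$ is admissible and $\sup\psi=0$. Put $\Psi(k)=\sup_{\ell\ge k}\psi$. Then
\begin{gather}
\psi\le\Psi(k)+C(k-\ell)_+,\label{K1}\\
\nu\big(\psi<\Psi(\ell)-CL\big)\le S^{-2},\label{K2}\\
\osc\psi\lesssim R.\label{K3}
\end{gather}
\end{proposition}
\begin{proof}
The function $\psi+C\ell$ is plurisubharmonic off $D$. The maximum principle gives \eqref{K1}, and in particular $\Psi(k)\ge-Ck$.

For large $k$, the maximum principle on discs transverse to $D$ gives $\sup_{\ell=k}\psi\ge\Psi(k)-C$. Thus the plurisubharmonic function $\psi-\Psi(k)+C(\ell-k)$ is at most $C$ on the connected shell $\{|\ell-k|<3\}$, and at least $-C$ somewhere on $\{\ell=k\}$. The local compactness and exponential integrability of plurisubharmonic functions \cite{Ho}, used in the charts of level $k$, give
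\[
\int_{k\le\ell\le k+1}e^{-(\psi-\Psi(k))/C}\,m\le C .
\]
For bounded $k$ this follows from (K). Summing over $k$ gives $\int e^{-(\psi-\Psi(\ell))/C}\nu\le CS$, which implies \eqref{K2}.

Let $CR\le K\le3S$ and $t=\Psi(K)-CL$. By \eqref{K2}, $\nu(\psi<t)\le CR/K$. Let $\e>0$ be small, so that $\omega'+\e\,dd^c\sigma_{2K}\ge\frac12\omega'+\e\chi_{2K}$. If $\Psi(2K)<t-2\e K$, then $\{\psi<t+\e\sigma_{2K}\}$ contains $\{\ell\ge2K\}$. The comparison principle and \eqref{chik} then give $\e\le C\nu(\psi<t)\le CR/K$. Taking $\e$ to be a larger multiple of $R/K$, we conclude that
\[
\Psi(2K)\ge\Psi(K)-C(L+R).
\]
After at most $CL$ doublings we obtain $-\Psi(3S)\lesssim R$. Finally $\nu(\psi<\Psi(3S)-CL)\le2S^{-2}$, and Lemma \ref{barrier} gives \eqref{K3}.
\end{proof}

\begin{corollary}\label{poincare}
Let $\varpi\in[\omega']$ be the K\"ahler form whose volume form is a constant multiple of $\mu$. If $w\ge0$ is Lipschitz and $\mu(w>0)\le V/2$, then $\int w^2\mu\lesssim R\|dw\|^2_\varpi$. Hence $\int w^2\mu\lesssim R\|dw\|_\varpi^2$ for every $w$ with $\int w\mu=0$.
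\end{corollary}
\begin{proof}
After replacing $w$ by $(w-\e)_+$, we can choose an admissible $\nu$ of the same mass as $\varpi^2$ with $\nu\ge\frac32\varpi^2$ on the support of $w$. Solve $(\varpi+dd^cr)^2=\nu$. Then $\osc r\lesssim R$ by \eqref{K3}, and $dd^cr\w\varpi\ge\frac15\varpi^2$ on the support of $w$. Now use \eqref{hardy}. For the last assertion, cut $w$ at a median.
\end{proof}

From now on $\varpi=\omega_0+dd^c\psi_\mu$ is the K\"ahler form with $\varpi^2=\mu$.

\subsection{A primitive of the $(0,2)$-part}

Call a smooth real $1$-form $\alpha$ \emph{controlled} if
\begin{equation}\label{controlled}
i\alpha^{1,0}\w\alpha^{0,1}\le\Lambda\chi+dd^cr\qquad\text{with }\Lambda\lesssim1,\quad\osc r\lesssim R .
\end{equation}
Then $\|\alpha\|_\Sigma\lesssim1$ for every taming $\Sigma$ in a bounded set of classes. Bounded linear combinations of two controlled forms are controlled.

\begin{proposition}\label{gauge}
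There is a controlled form $\alpha$ with $(d\alpha)^{0,2}=-a\ol\Omega$.
\end{proposition}
\begin{proof}
We construct $\alpha^{0,1}$. By a partition of unity, split $-a\ol\Omega$ into a piece supported in $\{\ell\ge3S-2\}$ and pieces $b_k$ for integers $k\le3S$. Each $b_k$ is supported in $\{|\ell-k|\le1\}$ and in one chart of level $k$. There are boundedly many for each $k$, and we suppress the extra index. The first piece has $\chi$-norm at most $Ce^{S-\ell/2}\le C$, so it has a bounded smooth $\ol\pa$-primitive.

Write $b_k=a_k\,d\ol\zeta\w d\ol z_2$ and let $m_k$ be the $L^1$ norm of $a_k$ in the chart. Since $a<1$, we have $|a_k|\le C$. Also $\sum m_k\le C$ and $\sum km_k\le CR$. Let $N$ be the Newton potential solving $N_{\zeta\ol\zeta}+N_{2\ol2}=a_k$. Let $\alpha_k'$ be $N_\zeta d\ol z_2-N_2d\ol\zeta$, multiplied by a cutoff function equal to $1$ near the support of $a_k$ and supported in $\{|\ell-k|<2\}$. The remainder $b_k-\ol\pa\alpha_k'$ has $C^1$ norm at most $Cm_k$.

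Let $\alpha_k''$ be the $\ol\pa$-primitive of this remainder of least norm for $(\chi_k,dV_k)$. H\"ormander's estimate for the bundle $K_X^{-1}$ gives $\int|\alpha''_k|_{\chi_k}^2dV_k\le Cm_k^2$. The form $\alpha_k''$ is $\ol\pa^*$-closed. Interior elliptic estimates in the charts of all levels $j\le k$ give $|\alpha_k''|_{\chi_k}\le Cm_k$ on $X$. By the Cauchy--Schwarz inequality, $\alpha''=\sum\alpha_k''$ satisfies
\[
i\,\ol{\alpha''}\w\alpha''\le C\sum m_k\chi_k .
\]

For $\alpha_k'$ we have $|\alpha_k'(x)|\le C\int|a_k(y)||x-y|^{-3}dy$. Let $t$ run over the dyadic numbers between $S^{-2}$ and the size of the chart. Since $a_k$ is bounded,
\[
|\alpha'_k(x)|^2\le CS^{-4}+CL\sum_tt^{-2}\int_{|y-x|<t}|a_k| .
\]
The last term is at most $C$ times the least eigenvalue of $dd^cr_k$, where
\[
r_k(x)=L\sum_t\int|a_k(y)|\log(|x-y|^2+t^2)\,dy .
\]
We have $|r_k|\le CL^3m_k$. At a fixed distance from the support of $a_k$, the $C^2$ norm of $r_k$ is at most $CL^2m_k$. Multiply $r_k$ by a cutoff function equal to $1$ on the support of $\alpha'_k$, and call the result $\tilde r_k$. Then
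\[
i\,\ol{\alpha_k'}\w\alpha_k'\le C\,dd^c\tilde r_k+C'(L^2m_k+S^{-4})\chi_k .
\]
The supports of the $\alpha_k'$ have bounded overlap. Summing, and using $\chi_k=\chi+dd^c\sigma_k$ with $\osc\sigma_k\le k$, we obtain \eqref{controlled}.
\end{proof}

\subsection{Comparison with K\"ahler metrics}

\begin{proposition}\label{compare}
Let $F'=\omega_0+\kappa\chi+d\alpha+dd^cu$ be taming, with $|\kappa|\le\kappa_0$, $\alpha$ controlled and $F'^2$ admissible. Let $\omega_\psi=\omega_0+\kappa\chi+dd^c\psi$ be the K\"ahler form with $\omega_\psi^2=F'^2$, and put $z=u-\psi$. Then:
\begin{enumerate}
\item[\rm(i)] $\|dz\|_{F'}\lesssim1$ and $\|dz\|_{\varpi+\chi}\lesssim R^{1/4}$;
\item[\rm(ii)] $\|z-\bar z\|_{L^2(\mu)}\lesssim R^{3/4}$, where the bar denotes the $\mu$-mean;
\item[\rm(iii)] outside a set of $\mu$-measure at most $S^{-2}$, $u$ equals a constant plus $\tilde O(R)$.
\end{enumerate}
\end{proposition}
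\begin{proof}
The form $\Sigma=F'+\omega_\psi$ satisfies $\Sigma^2\le2(\Sigma^{1,1})^2$ and $(d\alpha+dd^cz)\w\Sigma=0$. Testing with $z$ gives $\|dz\|_\Sigma\le C\|\alpha\|_\Sigma\lesssim1$.

We change the metric by an integration by parts of B\l ocki's type \cite{Bl}. For a fixed large $N$ put $r=\psi_\mu-N\psi$ and $\Theta=N\omega_\psi+dd^cr\ge\varpi+\chi$. Since $dd^cz=F'-\omega_\psi-d\alpha$, Stokes' theorem gives
\[
\|dz\|_\Theta^2-N\|dz\|^2_{\omega_\psi}=\int dz\w d^cr\w(F'-\omega_\psi)-\int dz\w\alpha\w(\Theta-N\omega_\psi).
\]
By \eqref{pshenergy} and \eqref{K3}, $\|dr\|_\Sigma\lesssim R^{1/2}$. Thus $\|dz\|_\Theta^2\lesssim R^{1/2}+\|dz\|_\Theta$. This proves (i), and (ii) follows from Corollary \ref{poincare}.

For (iii), write instead $F'=\varpi'+d\alpha+dd^cz$, where $\varpi'$ is K\"ahler and $\varpi'^2$ is a constant multiple of $\mu$. By \eqref{K3} it suffices to treat this $z$, normalized to have $\mu$-median zero. Put $\Sigma=F'+\varpi'$, so that $\Sigma^2\le C(\Sigma^{1,1})^2$. For real $\lambda\neq0$ put $w=e^{z/2\lambda}$ and
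\[
A_1=\int w^2|dz|_\Sigma^2,\qquad A_2=\int w^2|\alpha|^2_\Sigma,\qquad A_3=\int w^2\mu .
\]
Testing $(d\alpha+dd^cz)\w\Sigma=F'^2-\varpi'^2$ with $w^2$ gives $A_1\le CA_2+C|\lambda|A_3$. By \eqref{K3}, inequality \eqref{controlled} also holds with $\varpi'$ in place of $\chi$. Use \eqref{hardy}, and then integrate by parts with $\Sigma=2\varpi'+d\alpha+dd^cz$:
\[
A_2\lesssim\int w^2\varpi'\w\Sigma+R\|dw\|_\Sigma^2\lesssim A_3+\frac{A_1+A_2}{|\lambda|}+\frac{RA_1}{\lambda^2}.
\]
Take $|\lambda|=L^NR$ with $N$ fixed and large. Then $A_1\le C|\lambda|A_3$, so $\|dw\|^2_{\varpi'}\le CA_3/|\lambda|$. Corollary \ref{poincare} gives $\int(w-1)_+^2\mu\le A_3/4$, and hence $A_3\le4V$. Using both signs of $\lambda$, we obtain (iii) from Chebyshev's inequality.
\end{proof}

The function $\varphi$ is not quasi-plurisubharmonic with uniform constants. The next lemma bounds it, from either side, by a difference of the potentials just estimated. It applies to any element of $\V$.

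\begin{lemma}\label{aux}
Suppose that $1-a\ge\delta>0$, $|\kappa|\le\kappa_0$ and $\kappa\ge-\delta/4c$. There is a smooth function $y\le\kappa\varphi$ such that $F_\kappa=F+\kappa\chi+dd^cy$ is taming and
\begin{equation}\label{aux1}
F_\kappa^2\le(1+2c|\kappa|+c^2\kappa^2/\delta)\,v .
\end{equation}
Moreover,
\begin{align}
&\int(1-e^{y-\kappa\varphi})\,v\le C\kappa^2/\delta^2,\qquad\int|F_\kappa^2-v|\le C|\kappa|&&\text{if }|\kappa|\le\delta/4c,\label{aux2}\\
&\int e^{y-\kappa\varphi}\,v\ge V/(1+c\kappa/\delta)&&\text{if }\kappa>0.\label{aux3}
\end{align}
\end{lemma}
\begin{proof}
We have $\int(\omega+\kappa\chi)^2\ge(\delta+2c\kappa)V>0$. By (B) and (C) there is $y$ such that $\omega_\kappa=\omega+\kappa\chi+dd^cy>0$ and
\[
\omega_\kappa^2=e^{y-\kappa\varphi}\,\nu,\qquad\nu=\frac{(1-a+c\kappa)^2}{1-a}\,v=\omega^2+2c\kappa v+\frac{c^2\kappa^2}{1-a}\,v .
\]
At a maximum of $y-\kappa\varphi$, equation \eqref{defphi} gives $\omega_\kappa\w\omega\le(1-a+c\kappa)v$, and hence $\omega_\kappa^2\le\nu$. So $y\le\kappa\varphi$ everywhere. Since $F_\kappa^2=\omega_\kappa^2+av$, we get \eqref{aux1}. Both \eqref{aux2} and \eqref{aux3} now follow from
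\[
\int e^{y-\kappa\varphi}\nu=\int\omega^2+2c\kappa V+\kappa^2\int\chi^2 ,
\]
where for \eqref{aux2} we use $\nu\ge\delta v/2$.
\end{proof}

\section{The Mabuchi functional}\label{sec:energy}

\begin{proposition}\label{coercive}
If $\M_\tau(v)\le C$ for some $\tau\in[0,1]$, then $R\lesssim1$.
\end{proposition}

We compute $\E(v)$ along $v_t=(1-t)v_0+tv$, so that $\dot v=v-v_0$. By \eqref{fS},
\[
1-a_t\ge\delta_t:=C^{-1}(1-t+S^{-1}),\qquad\int_0^1\frac{dt}{\delta_t}\lesssim1 .
\]
Write $F_t=\omega_0+d\alpha_t+dd^cu_t$, where $\alpha_t$ interpolates linearly between a fixed form for $v_0$ and the form of Proposition \ref{gauge}. Then $\alpha_t$ and $\dot\alpha$ are controlled. Let $(\omega_0+dd^c\psi_t)^2=v_t$ with $\sup\psi_t=0$, and put
\[
\psi=\psi_1,\qquad\I=-\int\psi\,v\ge0 .
\]

\begin{lemma}\label{crude}
$\E(v)\lesssim(R\,\I)^{1/2}+R^{3/4}$.
\end{lemma}
\begin{proof}
Let $\psi'$ be any potential as in Proposition \ref{kahler}, and put $\Sigma=2\omega_0+dd^c\psi$. We have $\|d\psi\|_\Sigma^2\le\I$ and $\|d\psi'\|_\Sigma^2\lesssim R$. Therefore
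\[
-\int\psi'v=-\int\psi'\omega_0^2+\int d\psi'\w d^c\psi\w\Sigma\lesssim1+(R\,\I)^{1/2}.
\]
Apply Lemma \ref{aux} to $v_t$ with parameters $\pm\kappa$, where $\kappa$ is a small fixed multiple of $\delta_t$. We get $y_\pm\le\pm\kappa\varphi_t$. Each $y_\pm$ is the difference of two functions $u$ as in Proposition \ref{compare}. By part (ii) and the last display,
\[
B:=1+\sum_\pm\|y_\pm-\bar y_\pm\|_{L^1(\mu)}\lesssim(R\,\I)^{1/2}+R^{3/4}.
\]
By \eqref{aux2}, $y_++y_-\ge-2$ on a set of $v_t$-measure at least $V/2$. Hence $\bar y_++\bar y_-\ge-CB$, and
\[
\kappa\frac d{dt}\E(v_t)=-\kappa\int\varphi_t(v-v_0)\le-\int y_+v-\int y_-v_0\le CB .
\]
Now integrate in $t$.
\end{proof}

\begin{lemma}\label{sharp}
$\int\ell\,v-\E(v)\ge\frac{2c}3\,\I+\tilde O(R^{17/20})$.
\end{lemma}
\begin{proof}
Let $\dot F_t=dd_I^c\xi$ and $E(t)=\|d\xi\|^2_{F_t}$, so that $\int\xi\dot v=-2E$. Write $\langle\xi\rangle_\nu$ for the mean with respect to a measure $\nu$. By \eqref{adjoint}, \eqref{defphi} and $dd^c\ell=\chi-2\pi[D]$,
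\begin{equation}\label{green}
\frac d{dt}\Big(\int\ell\,v_t-\E(v_t)\Big)=\int(\ell+\varphi_t)\dot v=2cV\big(\langle\xi\rangle_{v_t}-\langle\xi\rangle_{F_t|_D}\big).
\end{equation}
We split the difference into three terms by inserting $\langle\xi\rangle_{v_0}$ and $\langle\xi\rangle_{\chi|_D}$.

\emph{First term.} We have $V(\langle\xi\rangle_{v_t}-\langle\xi\rangle_{v_0})=-2tE$. Put $P(t)=-\int u_t\dot v$. From $2(d\dot\alpha+dd^c\dot u)\w F_t=\dot v$, \eqref{adjoint} and \eqref{cs},
\[
P'=2E+2\int\xi\,d\dot\alpha\w F_t=2E+\tilde O\big((E/\delta_t)^{1/2}\big).
\]
By Proposition \ref{compare}, $P=P_0+\tilde O(R^{3/4})$, where $P_0=-\int\psi_t\dot v=\tilde O(R)$. It follows that $\int_0^1E\,dt\lesssim R$ and $\int_0^1(E/\delta_t)^{1/2}dt\lesssim R^{1/2}$.

Let $\mathbf I,\mathbf J$ be Aubin's functionals, without division by $V$. Then $P_0$ is the derivative of $(\mathbf I-\mathbf J)(\psi_t)$. In dimension two $\mathbf I-\mathbf J\ge\mathbf I/3$, and $\mathbf I(\psi)\ge\I-C$. Also $P_0(1)\le\I$. Thus
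\begin{equation}\label{first}
\int_0^12tE\,dt=P_0(1)-\int_0^1P_0\,dt+\tilde O(R^{3/4})\le\tfrac23\I+\tilde O(R^{3/4}).
\end{equation}

\emph{Second term.} Put $d_0=\int\chi^2$. Add a fixed smooth function to $\ell$ to obtain $\tilde\ell$ with $dd^c\tilde\ell\w\chi=(d_0/V)v_0-2\pi[D]\w\chi$. With $\eta=d_I^c\xi-d^c\xi$,
\[
d_0\big(\langle\xi\rangle_{v_0}-\langle\xi\rangle_{\chi|_D}\big)=\int\tilde\ell\,\dot F_t\w\chi+\int d\tilde\ell\w\eta\w\chi .
\]
In pointwise norms, $|d\tilde\ell|_\chi\le Ce^{\ell/2}$ and $|\eta|^2_\chi\le Ca_t(\tr_\chi\omega_t)|d\xi|_g^2$. Since $e^\ell a_t\,dV=v_t$, the last integral is bounded in absolute value by
\[
C\Big(\int\chi\w F_t\Big)^{1/2}\Big(\int|d\xi|_g^2\,v_t\Big)^{1/2}\le C(E/\delta_t)^{1/2}.
\]
So $\langle\xi\rangle_{v_0}-\langle\xi\rangle_{\chi|_D}$ integrates in $t$ to $d_0^{-1}\int\ell\,F\w\chi+\tilde O(R^{1/2})$.

\emph{Third term.} Write $F_t|_D=k\chi|_D+dd^cp_t$ with $k$ constant. Since $I=J$ along $D$, the function $\dot p-\xi|_D$ is constant. Hence $\langle\xi\rangle_{\chi|_D}-\langle\xi\rangle_{F_t|_D}$ is a fixed positive multiple of $\frac d{dt}\int_Ddp_t\w d^cp_t$. Its integral is at least $-C$.

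By \eqref{green} and \eqref{first}, it remains to prove
\begin{equation}\label{last}
\frac V{d_0}\int\ell\,F\w\chi\ge\I+\tilde O(R^{17/20}).
\end{equation}
Let $K=R^{6/5}$. We have $\ell\ge-\sigma_K\ge0$ and $\|d\sigma_K\|_\chi^2\le CK$. Proposition \ref{compare}(i), \eqref{K1} and \eqref{chik} give
\begin{align*}
\int\ell\,F\w\chi&\ge-\int\sigma_K(\omega_0+dd^c\psi)\w\chi+\tilde O(K^{1/2}R^{1/4})\\
&\ge\int\psi\,(\chi-\chi_K)\w\chi+\tilde O(R^{17/20})\ \ge\ -d_0\Psi(K)+\tilde O(R^{17/20}).
\end{align*}
On the other hand $v(\ell>K)\le R/K$, so \eqref{K2} and \eqref{K3} give $\I\le-V\Psi(K)+\tilde O(R^2/K)$. This proves \eqref{last}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coercive}]
The measure $m/\ell^2$ is finite. By Jensen's inequality,
\[
\int v\log\frac v{(1-a)dV}\ge\int\ell\,v+\int v\log\frac vm\ge\int\ell\,v-C\log R-C .
\]
Thus $\int\ell\,v-\tau\E(v)\le C\log R+C$. If $\E(v)\le0$, then $R\le C$. Otherwise the inequality also holds with $\tau=1$. Lemma \ref{sharp} gives $\I\lesssim R^{17/20}$, and Lemma \ref{crude} then gives $\E(v)\lesssim R^{37/40}$. Hence $R\lesssim R^{37/40}$, that is, $R\lesssim1$.
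\end{proof}

\section{The upper bound for $f$}\label{sec:upper}

\begin{theorem}\label{upper}
Solutions of \eqref{path} with $\M_\tau\le C$ satisfy a uniform upper bound for $f$.
\end{theorem}
\begin{proof}
Suppose that $S=\sup f\to\infty$ along a sequence of such solutions. By Proposition \ref{coercive}, $R\lesssim1$. We use Lemma \ref{aux} twice, with $\delta=1/2S$. In both cases $F_\kappa^2$ is admissible by \eqref{aux1}. Write
\[
F=\omega_0+d\alpha+dd^cu,\qquad F_\kappa=\omega_0+\kappa\chi+d\alpha+dd^c(u+y).
\]
Proposition \ref{compare} applies to $u$ and to $u+y$.

\emph{Step 1: $\kappa=-S^{-31/30}$.} By Proposition \ref{compare}, \eqref{pshenergy} and \eqref{K3},
\[
\|du\|_{F+\chi}+\|d(u+y)\|_{F_\kappa+\chi}+\|y-\bar y\|_{L^2(\mu)}\lesssim1 .
\]
Testing $(\kappa\chi+dd^cy)\w(F+F_\kappa)=F_\kappa^2-v$ with $y-\bar y$ gives
\[
\|dy\|^2_{F+F_\kappa}=-\int(y-\bar y)(F_\kappa^2-v)+\kappa\int(y-\bar y)\chi\w(F+F_\kappa)\lesssim|\kappa|^{1/2}.
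\]
For the first integral we used \eqref{aux2} and $|F_\kappa^2-v|\le C\mu$. The second integral is $\tilde O(1)$, after integrating the exact parts of $F$ and $F_\kappa$ by parts.

Write $F-\varpi=d\gamma$ with $\gamma=\alpha+d^c(u-\psi_\mu)$. The preceding bounds give $\|\gamma\|_{F+F_\kappa+\chi}\lesssim1$. By Stokes' theorem,
\[
\|dy\|_\varpi^2=\|dy\|_F^2-\int dy\w\gamma\w(F_\kappa^{1,1}-F^{1,1}-\kappa\chi)\lesssim|\kappa|^{1/4}.
\]
Only $(1,1)$-forms occur in this integral, so the Cauchy--Schwarz inequality loses no power of $\delta$. Corollary \ref{poincare} shows that $|y-\bar y|\le|\kappa|^{1/16}$ outside a set of $\mu$-measure $\lesssim|\kappa|^{1/8}$.

Put $\varphi_*=\bar y/\kappa$. Since $\varphi\le y/\kappa$ and $|\kappa|^{-15/16}=S^{31/32}$,
\begin{equation}\label{above}
\varphi\le\varphi_*+o(S)\quad\text{outside a set of $\mu$-measure }o(1).
\end{equation}
By \eqref{aux2}, $\kappa\varphi-y\le S^{-1/20}$ outside a set of $v$-measure $CS^{-1/60}$. Since $S^{-1/20}/|\kappa|=S^{59/60}$,
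\begin{equation}\label{below}
\varphi\ge\varphi_*-o(S)\quad\text{outside a set of $v$-measure }CS^{-1/60}.
\end{equation}

\emph{Step 2: $\kappa=S^{-99/100}$.} By Proposition \ref{compare}(iii), there is a constant $y_*$ such that $y=y_*+\tilde O(1)$ outside a set of $v$-measure $CS^{-2}$. By \eqref{aux3}, $y\ge\kappa\varphi-L$ on a set of $v$-measure at least $C^{-1}S^{-1/100}$. For large $S$ this set contains a point where both $y=y_*+\tilde O(1)$ and \eqref{below} hold. Hence $y_*/\kappa\ge\varphi_*-o(S)$. Since $\varphi\ge y/\kappa$, we obtain
\[
\varphi\ge\varphi_*-o(S)\quad\text{outside a set of $v$-measure }CS^{-2}.
\]

\emph{Step 3.} Wherever $\chi+dd^c\varphi\ge0$, equation \eqref{defphi} gives
\[
(\chi+dd^c\varphi)^2\le\nu:=\frac{c^2v}{1-a}\le C\min(Sv,\,e^SdV).
\]
The exceptional set of Step 2 has $\nu$-measure at most $C/S$. Lemma \ref{barrier} with $\e=CS^{-1/2}$ gives $\inf\varphi\ge\varphi_*-o(S)$.

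By \eqref{path} and \eqref{above}, $S-f=\tau(\varphi-\inf\varphi)=o(S)$ outside a set of $dV$-measure $o(1)$. So $a\to1$ in measure on compact subsets of $X\setminus D$. This contradicts $\int a\,m=V$, because $\int m=\infty$.
\end{proof}

\section{Higher order estimates}\label{sec:higher}

\begin{theorem}\label{higher}
A set of solutions of \eqref{path} on which $f$ is uniformly bounded above is relatively compact in $\V$ for the $C^\infty$ topology.
\end{theorem}

The scheme of the proof is that of \cite{CC}. The additional terms come from the torsion of $\omega$.

Now $v\le C\,dV$ and $1-a\ge\delta$ for a fixed $\delta>0$. Functions are integrated against $\chi^2$. Put
\[
T=\tr_\chi\omega,\qquad e^\rho=\frac{\omega^2}{\chi^2},\qquad \Lap w=\frac{dd^cw\w F}{\chi^2},\qquad|\nabla w|^2=\frac{|dw|_F^2}{\chi^2}.
\]
By \eqref{deff}, $\rho-f$ and $e^{-f}F^{2,0}$ are smooth functions of $(x,e^f)\in X\times[0,C]$. From this and \eqref{path},
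\begin{equation}\label{basic}
e^{f/2}\le CT,\qquad|\Lap f|\le CT,\qquad|dw|_\chi^2\le CTe^{-f}|\nabla w|^2,\qquad\int T\le C .
\end{equation}

\subsection{A background form}

Write $F=\omega_0+d\alpha+dd^cu_0$, where $\alpha^{0,1}$ is now the $\ol\pa^*_\chi$-closed primitive of $F^{0,2}$ and $\sup u_0=0$. The forms $\alpha$ are bounded in every $W^{1,q}$, so they are relatively compact in $C^0$. Since $d\alpha\w\chi=0$, we have $\Delta_\chi u_0=T-\tr_\chi\omega_0$, where $\Delta_\chi=\tr_\chi dd^c$. Hence $\|u_0\|_{L^1}\le C$ and $\|du_0\|_{L^\infty}\le C\|T\|_{L^5}$.

Given $\e>0$, choose finitely many of our solutions whose forms $\alpha$ are $\e$-dense in $C^0$. By (B), we can add a $dd^c$-exact form to each of them to obtain a form $F_*$ with $F_*^{1,1}\ge\delta_1\chi$, where $\delta_1=\min(\kappa_0,\delta/4c)$ is independent of $\e$. Every solution can then be written as
\[
F=F_*+d\gamma+dd^cu,\qquad|\gamma|_\chi\le\e,
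\]
with $u-u_0$ in a finite set of smooth functions. By \eqref{structure}, $F_*\w F\ge\delta_1\chi\w F$.

\begin{lemma}\label{Lq}
$e^{-u_0}$ and $e^{-f}$ are bounded in $L^q$ for every $q<\infty$.
\end{lemma}
\begin{proof}
With $\Sigma=F+\frac12\delta_1\chi$ we have $(d\gamma+dd^cu)\w\Sigma\le v-\frac12\delta_1\chi\w F$. Test with $e^{-qu}$ and take $q\e^2$ small. By \eqref{cs}, $w=e^{-qu/2}$ satisfies $\|dw\|_{L^2}\le C\|w\|_{L^2}$, so $\|w\|_{L^4}\le C\|w\|_{L^2}$. Since $u$ is bounded in $L^1$, the measure of $\{w>A\}$ tends to zero uniformly as $A\to\infty$. Hence $\|w\|_{L^2}\le C$.

For a function $Q$ and $p\ge1$ put $G=e^{pQ}$. Then $\int G\Lap Q=-p\int G|\nabla Q|^2$. Given $\lambda\ge1$, if $\e$ is small in terms of $p$ and $\lambda$, integration by parts gives
\begin{equation}\label{uterm}
-\lambda\int G\Lap u\ge\int G\Big(\frac{\lambda\delta_1}4T-C\lambda e^f-\frac p4|\nabla Q|^2\Big).
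\end{equation}
Take $Q=-f-\lambda u$ with $\lambda$ large. By \eqref{basic} we get $\int Ge^{f/2}\le C\int GT\le C\int Ge^f$. The part of the last integral where $f$ is very negative is absorbed on the left. The rest is at most $C\int e^{-p\lambda u}\le C$. Since $u$ is bounded above and $p$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Integral estimates of the metric}

\begin{lemma}\label{TLq}
$T$ is bounded in $L^q$ for every $q<\infty$.
\end{lemma}
\begin{proof}
Commas denote covariant derivatives of $\chi$ in a $\chi$-unitary frame. The equation $dF=0$ reads
\begin{equation}\label{torsion}
g_{k\bar l,i}-g_{i\bar l,k}=B_{ik,\bar l},
\end{equation}
where $B$ is a constant multiple of $F^{2,0}$. Put $t_i=-B_{ik,\bar k}$, so that $g_{i\bar k,k}=T_i+t_i$. Using \eqref{torsion} twice and commuting derivatives, we find
\begin{equation}\label{AY}
g^{i\bar j}\big(T_{i\bar j}+t_{i,\bar j}+\bar t_{\bar j,i}\big)=\Delta_\chi\rho+\mathcal T+O(T\tr_g\chi),\qquad\mathcal T=g^{i\bar q}g^{p\bar j}g_{i\bar j,k}g_{p\bar q,\bar k}.
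\end{equation}
The Cauchy--Schwarz inequality gives $|\pa T|_g^2+2\re\langle\pa T,t\rangle_g\le|\pa T+t|_g^2\le T\mathcal T$. With $\Gamma=i(\bar t-t)$, it follows that
\begin{equation}\label{AY2}
\Lap\log T\ge-\frac{d(\Gamma/T)\w\omega}{\chi^2}+\frac{e^\rho}{2T}\Delta_\chi\rho-CT .
\end{equation}

Let $p\ge5$, $Q=\log T+h(f)-\lambda u$ and $G=e^{pQ}$, where $h'=-\Lambda\exp(-Ae^f)$. The constants $A,\Lambda,\lambda,\e$ will be chosen in this order. Multiply \eqref{AY2} by $G$ and integrate. By \eqref{basic}, $|\Gamma|_\chi^2+|d\omega|_\chi^2\le CTe^f(1+|\nabla f|^2)$. After integration by parts, the first term on the right contributes at least
\[
-\int G\Big(\frac p4|\nabla Q|^2+Cp\,e^f(1+|\nabla f|^2)\Big).
\]
For the second term, put $\langle dw,dw'\rangle_*=\frac{e^\rho}{2T}\re\langle\pa w,\pa w'\rangle_\chi$, so that $|dw|_*\le C|\nabla w|$. This term contributes
\[
-\int G\,\big\langle(p-1)dQ+d\rho+h'df-\lambda\,du,\ d\rho\big\rangle_* .
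\]
Here $d\rho=(1+O(e^f))df+O(1)$ and $e^f/T\le CT$. So the contribution is at least
\[
\int G\Big(\big(\tfrac12|h'|-Cp\big)|df|_*^2-C|h'|e^f|\nabla f|^2-\frac p4|\nabla Q|^2-C(p+|h'|)T-C\lambda^2|du|_*^2\Big).
\]
Finally $\Lap h(f)\ge A|h'|e^f|\nabla f|^2-C|h'|T$. Choose $A$ large, and then $\Lambda$ so large that $|h'|\gg p$ on the range of $f$. All negative terms containing $df$ are then absorbed. Since $|h'|\le\Lambda$, we can use \eqref{uterm} with $\lambda$ large to obtain
\[
\int GT\le C\int G\,(1+N^2/T),\qquad N=1+\|du\|_{L^\infty}.
\]
The region $T\ge CN$ is absorbed on the left. The function $G/T^p$ is bounded below, and is bounded in $L^1$ by Lemma \ref{Lq}. Hence $\|T\|_{L^{p+1}}\le CN\le C\|T\|_{L^5}$. Interpolation with the $L^1$ bound proves the lemma.
\end{proof}

We will use the following consequence. If $Y>0$ and $\Lap Y\ge-C(1+T)^NY$, then
\begin{equation}\label{moser}
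\sup Y\le C_s\|Y\|_{L^s}\qquad\text{for every }s>0.
\end{equation}
Indeed, test with $Y^{q-1}$ for $q\ge2$. By \eqref{basic}, Lemmas \ref{Lq} and \ref{TLq}, and H\"older's inequality, $\|dY^{q/2}\|^2_{L^{3/2}}\le Cq\|Y^{q/2}\|^2_{L^{11/5}}$. Since $W^{1,3/2}\subset L^{12/5}$, Moser iteration and interpolation give \eqref{moser}. Taking $Y=e^{-f}$ shows that $f$ is bounded. In particular $T\ge C^{-1}$.

\subsection{Pointwise estimates}

\begin{lemma}\label{pointwise}
$T$ and $|\pa f|_g$ are bounded.
\end{lemma}
\begin{proof}
Let $\nabla$ now denote the Chern connection of $g$, and put $\square=g^{i\bar j}\pa_i\pa_{\bar j}$. Let $s=|\pa f|_g$, let $H$ be the norm of the full Chern Hessian of $f$, and let $\Upsilon$ be the $\chi$-norm of $(g_{i\bar j,k})$. In this proof the constants in $O(\cdot)$ may be powers of $T$. Primes denote derivatives in $f$ at a fixed point of $X$. From $f-\ell=\theta+e^\theta$ and $\omega^2=a(1-a)m$,
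\[
a'=a(1-a)^2,\qquad\rho'=(1-2a)(1-a),\qquad\rho''=(4a-3)a(1-a)^2 .
\]

By \eqref{torsion}, the Chern torsion is $\mathsf T_{ik\bar l}=B'_{ik}f_{\bar l}+O(1)$. Choose a $g$-unitary frame with $f_1=s$ and $f_2=0$, and put $B'_{21}=-\bar b$ and $z=\nabla_2f_1$. In coordinates with $\Omega=dz_1\w dz_2$ we have $\det g=a(1-a)$ and $\mathsf T_{12\bar l}=-ia_{\bar l}$. Hence $|b|^2=a(1-a)^3$, and by continuity this also holds on $D$. Moreover $\nabla_1f_2=z-\bar bs^2+O(s)$.

The Bochner formula and the first Bianchi identity give
\begin{align*}
\square s^2&=\sum|\nabla_if_k|^2+\sum|f_{i\bar k}|^2+2s\re\big((\square f)_1-\mathsf T_{i1\bar q}f_{q\bar i}\big)+R_{i\bar i1\bar1}s^2,\\
R_{i\bar i1\bar1}&=R_{1\bar1i\bar i}-\nabla_{\bar i}\mathsf T_{i1\bar1}-\ol{\nabla_{\bar1}\mathsf T_{i1\bar i}}\\
&=-\rho'f_{1\bar1}-(\rho''+|b|^2)s^2+2\re(bz)+O(1+s+\Upsilon).
\end{align*}
By \eqref{path}, $\square f=O(1)$ and $|\pa\square f|=O(1+s+\Upsilon)$. For a small constant $\eta>0$ put
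\[
W=e^hs^2,\qquad h=\tfrac12\rho+\log(1-a)+\eta e^f .
\]
Then $e^{-h}\square W=\mathcal Q+O(1+s^3+sH+(1+s^2)\Upsilon)$, where
\begin{align*}
\mathcal Q={}&|\nabla_1f_1|^2+|\nabla_2f_2|^2+|z|^2+|z-\bar bs^2|^2+\sum|f_{i\bar k}|^2-\rho'f_{1\bar1}s^2\\
&+2s^2\re\big(b(z+f_{2\bar1})+h'(\nabla_1f_1+f_{1\bar1})\big)+(h''+h'^2-\rho''-|b|^2)s^4 .
\end{align*}
Regard $\mathcal Q$ as a quadratic form in $s^2$ and the second derivatives. Restrict it to the subspace
\begin{equation}\label{constraints}
f_{1\bar1}+f_{2\bar2}=0,\qquad z+f_{2\bar1}=0,\qquad\nabla_1f_1+f_{1\bar1}+h's^2=0 .
\end{equation}
There it equals
\[
|\nabla_2f_2|^2+4\big|z-\tfrac14\bar bs^2\big|^2+3\big(f_{1\bar1}+\tfrac16(2h'-\rho')s^2\big)^2+q_0s^4,
\]
where
\begin{align*}
q_0&=h''-\rho''-\tfrac14|b|^2-\tfrac1{12}(2h'-\rho')^2\\
&=\tfrac1{12}a(1-a)^2(3-a)+\eta e^f\big(1+\tfrac23a(1-a)-\tfrac13\eta e^f\big)\ \ge\ C^{-1}.
\end{align*}
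So $\mathcal Q$ has bounded coefficients and is uniformly positive definite on this subspace. The squares of the three expressions in \eqref{constraints} are at most $C|\pa W|_g^2/W+O(1+s^2)$. We also have the trivial bound $\mathcal Q\ge C^{-1}H^2-Cs^4-O(s^2)$. Together these give
\[
\square W\ge C^{-1}(H^2+s^4)-C\min\big(|\pa W|_g^2/W,\ W^2\big)-O(1+\Upsilon^2).
\]

By \eqref{AY}, $\square T\ge T^{-2}\Upsilon^2-O(1+H+s^2+s\Upsilon)$. Hence, for large constants $K$ and $N$, the function $Y=W+KT^N$ satisfies
\[
\square Y\ge\Upsilon^2-C\min\big(|\pa W|_g^2/W,\ W^2\big)-O(1).
\]
Where $W$ exceeds a large multiple of a large power of $T$, we have $C|\pa W|_g^2/W\le4C|\pa Y|_g^2/Y+\Upsilon^2$. Elsewhere $W^2=O(1)$. Thus $\square Y\ge-C|\pa Y|_g^2/Y-O(1)$, and \eqref{moser} applies to a large power of $Y$. So $\sup Y\le C\int Y$. The last integral is bounded, by Lemma \ref{TLq} and $\int|\nabla f|^2=-\int f\Lap f\le C$.
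\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
By Lemma \ref{pointwise}, $f$ is uniformly Lipschitz. Hence $\rho$ and $d\alpha$ are bounded in $C^{1/2}$. The function $u_0$ solves
\[
\big(\omega_0+(d\alpha)^{1,1}+dd^cu_0\big)^2=e^\rho\chi^2,
\]
and $u_0$ and $\Delta_\chi u_0$ are bounded. By \cite[Theorem 1.1]{TWWY}, these bounds give a $C^{2,\gamma}$ bound for $u_0$ for some $\gamma>0$. Thus $F$ is bounded in $C^\gamma$.

If $F$ is bounded in $C^{k,\gamma}$, then \eqref{defphi} and \eqref{path} bound $f$, and hence $\rho$ and $d\alpha$, in $C^{k+2,\gamma}$. Schauder theory for the Monge--Amp\`ere equation then bounds $F$ in $C^{k+2,\gamma}$. So $f$ is bounded in $C^\infty$, and all limits lie in $\V$.
\end{proof}

\section{Existence, uniqueness and examples}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the map $v\mapsto f+\tau\varphi$ from $C^{k,\gamma}$ volume forms of mass $V$ to $C^{k,\gamma}$ functions modulo constants. Its linearization is the sum of the isomorphism $\dot v\mapsto\dot v/((1-a)^2v)$ and the operator $\dot v\mapsto\tau\dot\varphi$, which gains two derivatives. So it is Fredholm of index zero, and at a solution it is invertible by Lemma \ref{hessian}. Thus every solution lies on a locally unique smooth branch $v_\tau$. These solutions are smooth, by the bootstrap argument above.

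Along a branch, $\frac d{d\tau}\M_\tau(v_\tau)=-\E(v_\tau)$. Differentiating \eqref{path} and using Lemma \ref{hessian}, we obtain
\[
\frac d{d\tau}\E(v_\tau)=-\int\varphi\,\dot v=\int(\dot f+\tau\dot\varphi)\dot v\ge0 .
\]
So $\M_\tau(v_\tau)$ is concave in $\tau$, and hence bounded above on the branch. By Theorems \ref{upper} and \ref{higher}, every branch extends in both directions to all of $[0,1]$.

At $\tau=0$ there is exactly one solution. Hence there is exactly one branch, and exactly one solution at $\tau=1$. Lemma \ref{param} and Proposition \ref{scal} complete the proof.
\end{proof}

The general anticanonical curve of any del Pezzo surface is smooth, so the theorem applies to a dense open set of Poisson structures. By uniqueness and the implicit function theorem, the solution depends smoothly on $\beta$ and on the class. It is invariant under every automorphism of $X$ which preserves both.

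\begin{corollary}
For every smooth cubic form on $\mathbb C^3$, regarded as a Poisson structure on $\mathbb CP^2$, each K\"ahler class contains a unique generalized K\"ahler structure of symplectic type with this Poisson tensor and constant scalar curvature.
\end{corollary}

This settles the first of the nine cases in \cite[Section 7]{G2}. For small multiples of a given cubic, existence was proved in \cite{APS}. By uniqueness, those solutions belong to one smooth family defined for all nonzero multiples.

\begin{corollary}
Let $X$ be the blow-up of $\mathbb CP^2$ at one or two points. No K\"ahler class of $X$ contains a K\"ahler metric of constant scalar curvature. For each Poisson structure with smooth zero divisor, every K\"ahler class contains a unique generalized K\"ahler structure of symplectic type with this Poisson tensor and constant scalar curvature.
\end{corollary}
\begin{proof}
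The Lie algebra of holomorphic vector fields on $X$ is not reductive, so the first assertion is the Matsushima--Lichnerowicz theorem. The second is Theorem \ref{main}.
\end{proof}

\end{document}
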